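\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ol}{\overline}

\begin{document}
\title{On a filling problem for relations between contactomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We fill relations between commutators of smooth contactomorphisms. Let $G$ be the group of compactly supported contactomorphisms of a contact manifold of dimension at least $3$. We prove that the homotopy fiber of $BG^\delta\to BG$ has no integral homology in degrees $1$ and $2$. In particular the Schur multiplier of the identity component of $G$, as an abstract group, is its fundamental group.

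This settles the degree $2$ case of the contact Haefliger--Thurston conjecture stated by Nariman, for all cooriented contact manifolds. Degree $1$ is a theorem of Rybicki, which we recover on the way.

The method comes from the construction of orthogonal nets by David and Perstneva. We remove the main part of a small target with commutators, iterate on the error, and stack the infinitely many steps in disjoint shrinking slots.
\end{abstract}

\tableofcontents

\section{Introduction}\label{S1}

This article computes the second homology of groups of contactomorphisms, seen as discrete groups. The statement is in Subsection \ref{S11} and some comments follow in Subsection \ref{S12}. The history of the question and the origin of the method are in Subsection \ref{S13}.

\subsection{Flat contact bundles and the main statement}\label{S11}

Let $M$ be a manifold without boundary, of dimension $2n+1\geq3$, with a cooriented contact structure. Let $G$ be the group of compactly supported $C^\infty$ diffeomorphisms that preserve the structure and its coorientation. We write $G_0$ for its identity component and $G^\delta$ for $G$ with the discrete topology. The map
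\[
\eta:BG^\delta\to BG
\]
compares flat contact bundles with all contact bundles. Its homotopy fiber is the simplicial set $\X(M)$ whose $p$-simplices are the continuous maps $\Delta^p\to G$, with supports in a compact set, taken modulo right translations by $G$. Homology has integer coefficients throughout.

\begin{thm}\label{main}
We have $H_1(\X(M))=H_2(\X(M))=0$. Hence $\eta$ induces isomorphisms on $H_1$ and $H_2$, and a surjection on $H_3$.
\end{thm}

The second sentence follows from the first by the Serre spectral sequence. The fundamental group of $\X(M)$ is the universal cover $\widetilde G_0$ of $G_0$. By Hopf's theorem, $\widetilde G_0$ has no homology in degrees $1$ and $2$ as a discrete group, and we get the following.

\begin{cor}\label{cor}
Every central extension of the abstract group $\widetilde G_0$ splits. Thus $\widetilde G_0$ is the universal central extension of $G_0$, and $H_2(BG_0^\delta)\cong\pi_1(G_0)$.
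\end{cor}

\subsection{Some remarks and questions}\label{S12}

\begin{rem}[\bf About examples]
For the standard $\R^3$ the group $G$ is contractible, and for the standard $S^3$ it is homotopy equivalent to $U(2)$; see \cite{EM}. So the Schur multiplier is $0$ in the first case and $\Z$ in the second. No continuity is assumed on the extensions in Corollary \ref{cor}.
\end{rem}

\begin{rem}[\bf About dimension one]
The theorem is false for $n=0$, because of the Godbillon--Vey class. We use $n\geq1$ only in Lemma \ref{notcocycle}.
\end{rem}

\begin{rem}[\bf About what we do not prove]
We make no claim on $H_p(\X(M))$ for $p\geq3$. Lemma \ref{balance} is an exact computation with two entries, and we have no substitute for three. We also use all the derivatives, so finite smoothness is not covered.
\end{rem}

\begin{rem}[\bf A question about symplectic groups]
Section \ref{S8} uses the fact that a contact isotopy can shrink a ball. We do not know what replaces this for Hamiltonian or volume preserving groups.
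\end{rem}

\subsection{Motivation}\label{S13}

Haefliger and Thurston conjectured that for the full diffeomorphism group, $\eta$ is a homology isomorphism up to the dimension of $M$ and a surjection one degree higher. Degree $1$ is the perfectness theorem of Thurston \cite{Th} and Mather \cite{Ma2}; see \cite{Na,NY} for the history. On the basis of computations of Feigin, Nariman stated the same conjecture for contactomorphisms \cite[Section 2]{Na}.

For contact groups, perfectness was proved by Tsuboi in class $C^r$, $r<n+3/2$ \cite{Ts3}, and by Rybicki in class $C^\infty$ \cite{Ry}. Rybicki's theorem gives $H_1(\X(M))=0$. We know of no earlier vanishing theorem in degree $2$ for smooth contactomorphisms. The closest result in spirit is Tsuboi's theorem \cite{Ts2} that a codimension one foliation of a $3$-manifold with zero Godbillon--Vey number is cobordant to a \emph{limit} of null-cobordant ones. Passing from approximate fillings to a true one is also the main difficulty here.

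Our way around it is taken from David and Perstneva \cite{DP}. To reach a small diffeomorphism of an interval, they treat composition as addition and expand in a basis. They produce the missing terms by commutators whose entries have the square root of the size, and start again on the error. The steps are then piled up in thinner and thinner rectangles. Their last section also shows how to exploit copies of a map in disjoint slots. We run this scheme one degree higher, with a relation as the target instead of a map.

Other ideas are borrowed too. Infinite repetition is due to Mather \cite{Ma1}, and Tsuboi used it on $2$-cycles \cite{Ts1}. Proposition \ref{small} is a contact analogue of the theorems on small commutators of \cite{Ts1,HRT}. The calculus of symbols is Miller's \cite{Mi}. Section \ref{S5} is a quantitative Gelfand--Fuks argument \cite{Fu}, and the bookkeeping of norms is that of Nash and Moser \cite{Ha}.

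\medskip
The paper is organized as follows. Section \ref{S2} sets up the language and summarizes the proof. Sections \ref{S3}--\ref{S8} treat the standard $\R^{2n+1}$, and Section \ref{S9} passes to a general $M$.

\medskip\noindent
{\bfseries LLM disclosure:} this text was produced by an AI system and has not been refereed.

\section{First steps towards filling relations and a summary of the construction}\label{S2}

\subsection{The model space and small simplices}\label{S21}

Until Section \ref{S9}, $M$ is the Heisenberg group $\HH=\R^{2n}\times\R$, and $\X=\X(\HH)$. Points are $(v,t)$ with $v=(x,y)$. The contact form and the product are
\[
\alpha=dt+\tfrac12(x\,dy-y\,dx),\qquad (v,t)(v',t')=\big(v+v',\,t+t'-\tfrac12(x\cdot y'-y\cdot x')\big).
\]
Set $\delta_s(v,t)=(sv,s^2t)$. A \emph{similarity} of ratio $s$ is $\delta_s$ followed by a left translation. It is an affine contactomorphism, and on any bounded set it agrees with an element of $G_0$ (cut off the Hamiltonian of an isotopy). We use balls for the Kor\'anyi distance, which similarities multiply by $s$. The open ball of radius $R$ around $0$ is $B(R)$, and $B=B(1)$. A map is \emph{supported} in a ball if it is the identity outside.

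A function $u$ has a contact vector field $X_u$, with $\alpha(X_u)=u$:
\[
X_u=\big(u-\tfrac12v\cdot\partial_vu\big)\partial_t+\tfrac12u_t\,v\cdot\partial_v+u_x\cdot\partial_y-u_y\cdot\partial_x .
\]
Its time one flow is $\exp u$. The bracket $[u,u']=X_uu'-u_tu'$ satisfies $X_{[u,u']}=[X_u,X_{u'}]$. We write $\|u\|_r$ for the $C^r$ norm and $|g|_r=\|g-\id\|_r$. A set of maps is \emph{bounded} if each $|g|_r$ is bounded on it.

We use the usual chart by generating functions. With $z=t+\frac12x\cdot y$, a contactomorphism $g:(x,y,z)\mapsto(x',y',z')$ near the identity corresponds to a small function $F=F_g(x,y',z)$, with the same support, through
\begin{equation}\label{chart}
x'=x-F_{y'},\qquad y=\frac{y'-F_x}{1+F_z},\qquad z'=z+F-y'\cdot F_{y'} .
\end{equation}
To first order, $g=\id+X_F$. For $0\le s\le1$, let $g^{(s)}$ correspond to $sF_g$.

A bar simplex $[g_1|\dots|g_p]$ has the vertices $v_i=g_{i+1}\cdots g_p$, $0\le i\le p$. We use unnormalized bar chains. When the entries $g_i$ are small, we span the vertices by induction: if $\sigma'$ spans $v_0,\dots,v_{p-1}$, we take the cone $(\sigma'v_p^{-1})^{(s)}v_p$. This commutes with faces and right translations, so it defines a chain map $\st$ from small bar chains to chains of $\X$. Three facts will be used.

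\begin{itemize}
\item[(S1)] A small simplex $\sigma$ of $\X$ is homotopic to the straight simplex $\sigma_0$ with the same vertices, by $(\sigma\sigma_0^{-1})^{(s)}\sigma_0$. This homotopy is compatible with faces and right translations.
\item[(S2)] Both constructions commute with conjugation by $\delta_s$. For maps supported in $B$, they preserve bounds of the form ``$|g|_r\le C_r\eps$ for all $r$'', with new constants. For larger supports, ``small'' always means small after dilating into $B$.
\item[(S3)] Conjugation by $h\in G_0$ acts trivially on $H_*(\X)$. Indeed $h\sigma h^{-1}=h\sigma$ in $\X$, and $h$ can be deformed to the identity.
\end{itemize}

\subsection{Words, relations, and moves}\label{S22}

Set $[g,h]=ghg^{-1}h^{-1}$ and ${}^gh=ghg^{-1}$. A \emph{word} of length $L$ is a formal product of symbols $W=(g_1\wedge h_1)\cdots(g_L\wedge h_L)$. Its \emph{value} is $\ol W=\prod[g_i,h_i]$, and it is a \emph{relation} if $\ol W=1$. We let $|W|_r$ be the largest $|\cdot|_r$ of its entries. With $k_i=[g_i,h_i]$ and $p_i=k_1\cdots k_i$, set
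\[
\ch(W)=\sum_{i=1}^L\Big([g_i|h_i]-[h_i|g_i]-[k_i|h_ig_i]+[p_{i-1}|k_i]\Big).
\]
Then $\partial\ch(W)=[1]-[\ol W]$, so relations give cycles. In any group, every class of $H_2$ comes from a closed surface, hence from a relation \cite{Mi}.

In the list below, $k=[g,h]$ and $k'=[g',h']$, and the words on each line have the same value in a free group:
\begin{align}
&(g\wedge h)(h\wedge g)\sim\emptyset\sim1\wedge h,\label{I1}\\
&gg'\wedge h\sim({}^gg'\wedge{}^gh)(g\wedge h)\sim(g\wedge[g',h])(g'\wedge h)(g\wedge h),\label{I2}\\
&(g'\wedge h')(g\wedge h)\sim(g\wedge h)({}^{k^{-1}}g'\wedge{}^{k^{-1}}h')\sim(k'\wedge k)(g\wedge h)(g'\wedge h'),\label{I3}\\
&([f,g]\wedge{}^gh)([g,h]\wedge{}^hf)([h,f]\wedge{}^fg)\sim\emptyset,\label{I4}\\
&(g\wedge h)(g\wedge h')\sim(g\wedge hh')(h\wedge[h',g]).\label{I5}
\end{align}
Line \eqref{I4} is the Hall--Witt identity. We add the inverse identities, obtained by reversing the words and exchanging the two entries of each symbol. A \emph{move} applies one of these identities to a subword, with elements of $G$ as variables.

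\begin{lem}\label{move}
If a move turns $W$, of length $L$, into $W'$, then $\ch(W)-\ch(W')$ bounds a chain with at most $C(L+1)$ simplices. Its entries are products of at most $C(L+1)$ entries of $W$, variables of the move, and their inverses.
\end{lem}

\begin{proof}
For each identity $V\sim V'$, the cycle $\ch(V)-\ch(V')$ bounds a fixed chain in the free group, because free groups have no $H_2$. We specialize it. To insert it in a longer word, apply twice the formula
\[
\ch(VV')=\ch(V)+\ch(V')+[\ol V|\ol{V'}]-[\ol V|1]-\partial\sum_i[\ol V|p'_{i-1}|k'_i],
\]
where $p_i'$ and $k_i'$ refer to $V'$.
\end{proof}

\subsection{A summary of the proof and the main approximation result}

After subdivision, it is enough to fill small relations. Take one of size $\eps$. To first order it is a $2$-cycle of the Lie algebra, which bounds (Section \ref{S5}). We expand the linear filling in a Fourier series and realize each term by \eqref{I4}, with entries of size $\eps^{2/3}$. What is left is a longer but much smaller relation (Section \ref{S6}).

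We iterate (Section \ref{S7}), and get a filling with infinitely many simplices. Their sizes decay faster than any power of their number. So we can put them in disjoint slots, where infinitely many simplices become a single smooth one (Section \ref{S8}). This last step needs small commutators (Section \ref{S4}).

Here is one step of the iteration. We write $\eps^{-o(1)}$ for a quantity at most $C_\theta\eps^{-\theta}$ for each $\theta>0$.

\begin{thm}\label{step}
There are constants $A$, $C_*$, $\rho\geq1$ and $C_r$, depending only on $n$ (and $r$), with the following property. Given a sequence $(K_r)$ and a number $D$, there is a function $\Lambda=\Lambda(\eps)$ such that, for $\eps$ small,
\begin{equation}\label{Lam}
\log(1/\eps)\le\Lambda(\eps)\le\eps^{-o(1)},\qquad \Lambda(\eps)\le\Lambda(\eps^{5/4})^{9/10},
\end{equation}
and the following holds. Let $W$ be a relation of length $L\le\Lambda^D$, supported in $B$, with
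\begin{equation}\label{hyp}
|W|_0\le\eps\quad\text{and}\quad|W|_r\le K_r\eps^{-D}\Lambda^{9r/10}\ \text{ for all } r.
\end{equation}
Then there is a relation $W'$ of length at most $L\Lambda^{C_*}$ with
\begin{equation}\label{concl}
|W'|_0\le\eps^{5/4}\quad\text{and}\quad|W'|_r\le C_r\eps^{-A}\big(|W|_r+\Lambda^r\big)\ \text{ for all } r,
\end{equation}
and $\ch(W)-\ch(W')=\partial Y$. The chain $Y$ has $\eps^{-o(1)}$ simplices, whose entries satisfy $|g|_r\le K_r^*\eps^{1/2}$. Both $W'$ and $Y$ are supported in $B(\rho)$. The bounds on $Y$ depend only on $n$, $(K_r)$ and $D$.
\end{thm}

Two features matter. The new length is linear in $L$, and \eqref{concl} loses no derivative.

\section{Composition, flows, and errors}\label{S3}

In this section all supports lie in a fixed ball. Recall the interpolation inequality $\|u\|_s\le C\|u\|_0^{1-s/r}\|u\|_r^{s/r}$. Together with the chain rule, it gives $|fg|_r\le(1+C_r|f|_1)|g|_r+C_r|f|_r$ when $|f|_1$ and $|g|_1$ are bounded. Iterating this, and recalling the usual bounds for inverses and flows \cite{Ha}, we have
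\begin{equation}\label{tame}
|g_1\cdots g_L|_r\le C_r\sum_i|g_i|_r,\qquad|g^{-1}|_r\le C_r|g|_r,\qquad|\exp u|_r\le C_r\|u\|_{r+1},
\end{equation}
provided that $\sum|g_i|_1$, $|g|_1$ and $\|u\|_2$ are small. The constants do not depend on $L$.

Let $\eps$ be a small parameter. A function has \emph{order $a$}, and is denoted by $\OO_a$, if each of its $C^s$ norms is at most $\eps^{a}\eps^{-o(1)}$. A map $g$ has order $a$ if $g-\id$ does. This is only an upper bound. The exponent $a$ may vary with the object, but the factors $\eps^{-o(1)}$ are uniform.

Let $u,u'$ have orders $a,b>0$. Taylor's formula gives $\exp u=\id+X_u+\OO_{2a}$. If $g=\id+X_u+\OO_{2a}$ and $h=\id+X_{u'}+\OO_{2b}$, it also gives
\begin{equation}\label{comm}
[g,h]=\id-X_{[u,u']}+\OO_{a+b+\min(a,b)}.
\end{equation}
A product of $\eps^{-o(1)}$ maps $g_i$ of order $a$ is $\id+\sum(g_i-\id)+\OO_{2a}$. Conjugation by a map of positive order preserves orders.

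We need an approximate logarithm. Let $\ell(g)$ be the function $m\mapsto\alpha_m(g(m)-m)$, mollified at scale $\eps^2$. Then
\begin{equation}\label{log}
\|\ell(g)\|_{r+1}\le C_r\eps^{-2}|g|_r,\qquad g=\id+X_{\ell(g)}+\OO_{2a}\ \text{ if $g$ has order } a\le2.
\end{equation}
The first bound puts one derivative on the mollifier. For the second, \eqref{chart} gives $g=\id+X_{F_g}+\OO_{2a}$, so $\ell(g)=F_g+\OO_{2a}+\OO_{a+2}$.

Finally, if $\lambda$ is a similarity of ratio $s$ and $\lambda(0)$ stays in a bounded set, then
\begin{equation}\label{scale}
|\lambda g\lambda^{-1}|_r\le C_r\max(s^2,s^{-2r})\,|g|_r,
\end{equation}
whatever the support of $g$. Suppose that the $g_j\in G$ are supported in disjoint balls of a bounded set, and that $\sum|g_j|_r<\infty$ for all $r$. Then $\prod g_j=\id+\sum(g_j-\id)$ lies in $G$. Indeed it is a smooth bijection, it is contact in each ball, and its differential is the identity elsewhere.

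\section{Small maps are products of small commutators}\label{S4}

Let $p_1,\dots,p_{2n+1}$ be the functions $1,x_i,y_i$. Their fields generate the left translations. They are divergence free and form a frame, whose matrix has a polynomial inverse. Let $p_0=2t$. Its field is $E=v\cdot\partial_v+2t\partial_t$, which has divergence $2n+2$, and $[p_0,u]=Eu-2u$.

Write $E=\sum_{i\geq1}b_iX_{p_i}$ with polynomials $b_i$. Then $\sum_{i\ge1}[p_i,b_iu]=Eu+(2n+2)u$. With $a_0=-1/(2n+4)$ and $a_i=b_i/(2n+4)$, we get
\begin{equation}\label{brackets}
u=\sum_{i=0}^{2n+1}[p_i,a_iu]\qquad\text{and}\qquad\sum_{i=0}^{2n+1}a_iX_{p_i}=0 .
\end{equation}

\begin{pro}\label{small}
There is a constant $C_0$ with the following property. Let $\mathcal B$ be a bounded set of maps supported in $B$, and let $\eps$ be small enough. Every $f\in\mathcal B$ with $|f|_0\le\eps$ is the value of a word $W$ of length $2n+4$, supported in $B(C_0)$, with $|W|_r\le C_r(\mathcal B)\,\eps^{1/8}$.
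\end{pro}

\begin{proof}
Set $\eps_k=\eps^{(5/4)^k}$ and $f_0=f$. Fix a cut-off $\chi$, equal to $1$ on $B(3)$ and supported in $B(4)$. Given $f_k$, use the parameter $\eps_k$ and set
\[
g_{k,i}=\exp\big(\eps_k^{1/2}\chi p_i\big),\quad h_{k,i}=\exp\big(-\eps_k^{-1/2}a_i\,\ell(f_k)\big),\quad f_k=\Big(\prod_{i=0}^{2n+1}[g_{k,i},h_{k,i}]\Big)f_{k+1}.
\]
We check by induction that $f_k$ is supported in $B(2)$, that $|f_k|_0\le\eps_k$, and that
\[
1+|f_k|_r\le C_r^k\eps_k^{-12}(1+|f|_r).
\]
Since $C_r^k=\eps_k^{-o(1)}$, these bounds and interpolation show that $f_k$ has order $1$. So $g_{k,i}$ and $h_{k,i}$ have order $1/2$. By \eqref{comm}, \eqref{log} and \eqref{brackets}, $f_{k+1}$ has order $3/2$, hence $|f_{k+1}|_0\le\eps_{k+1}$. By \eqref{tame} and \eqref{log}, $1+|f_{k+1}|_r\le C_r\eps_k^{-3}(1+|f_k|_r)$, and $\eps_k^{-15}=\eps_{k+1}^{-12}$. The support grows by at most $C\eps_k^{1/2}$ in the Euclidean distance, which is summable. This closes the induction.

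Fix a similarity $T$ that maps $B(6)$ into $B(6)\setminus B(4)$. The balls $T^kB(4)$, $k\geq0$, are disjoint. Set
\[
g_i=\prod_{k\geq0}T^kg_{k,i}T^{-k},\qquad h_i=\prod_{k\geq0}T^kh_{k,i}T^{-k},\qquad F=\prod_{k\geq1}T^kf_kT^{-k}.
\]
By \eqref{scale}, these maps lie in $G$ and have norms at most $C_r\eps^{1/4}$. Comparing in each ball, we find $fF=\prod_i[g_i,h_i]\cdot T^{-1}FT$. That is, $f=\prod_i[g_i,h_i]\cdot[T^{-1},F]$.

It remains to get rid of the large entry. The map $T$ is a dilation about its fixed point, so on $B(6)$ it agrees with $\exp u$ for a fixed compactly supported $u$. Let $N=\lfloor\eps^{-1/8}\rfloor$, $h=\exp(-u/N)$, $F_j=h^jFh^{-j}$ and $b=F_{N-1}\cdots F_0$. Then $hbh^{-1}F=F_Nb$, so
\[
[T^{-1},F]=F_NF^{-1}=[h,b]\,[b,F].
\]
By \eqref{tame}, $|h|_r$ and $|b|_r$ are at most $C_r\eps^{1/8}$.
\end{proof}

Once a word $W(g)$ with value $g$ is chosen, we set $\varphi[g]=[1|1]-\ch(W(g))$, so that $\partial\varphi[g]=[g]$. For a $2$-simplex $\sigma$, we set
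\begin{equation}\label{zeta}
\zeta(\sigma)=\sigma-\varphi(\partial\sigma).
\end{equation}
This is a cycle of a fixed shape, and the linear extension of $\zeta$ is the identity on cycles.

\section{The linear problem}\label{S5}

A \emph{$k$-kernel} is a function in $C_c^\infty(\HH^k)$. The formulas
\[
\partial_2(u\otimes v)=[u,v],\qquad\partial_3(u\otimes v\otimes w)=[u,v]\otimes w+[v,w]\otimes u+[w,u]\otimes v
\]
extend to all kernels, as differential operators followed by restrictions to diagonals. We have $\partial_2\partial_3=0$. Fix a cut-off $\chi$ equal to $1$ on a large ball, and set $\Sigma(u)=\sum_i\chi p_i\otimes a_iu$.

\begin{pro}\label{linear}
There are a ball $B_1\supset B(2)$ and an integer $d$ with the following property. For each $2$-kernel $\cc$ supported in $B(2)^2$, there is a $3$-kernel $\bb$ supported in $B_1^3$, with $\|\bb\|_r\le C_r\|\cc\|_{r+d}$, such that $\cc-\Sigma(\partial_2\cc)-\partial_3\bb$ is symmetric.
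\end{pro}

We take $B_1$ to contain the support of $\chi$. One linear form needs separate treatment. Set $q=n+3$, and let $\omega$ be the form on $2$-kernels given by $\omega(u\otimes v)=\int(\partial_t^qu)\,v$.

\begin{lem}\label{notcocycle}
There are $u,v,w$ supported in $B$ with $\omega(\partial_3(u\otimes v\otimes w))\neq0$.
\end{lem}

\begin{proof}
Take $U\phi$, $V\phi$, $W\phi$, where $U,V,W$ depend on $(x,y)$ and $\phi$ depends on $t$. With the Poisson bracket $\{\,,\}$, we have $[U\phi,V\phi]=\{U,V\}\phi^2+P\phi\phi'$ for some $P(x,y)$. So the number in question is, up to its sign,
\[
3\int\{U,V\}W\int\phi^2\phi^{(q)}+c\int\phi\phi'\phi^{(q)},
\]
where $c$ does not depend on $\phi$. Since $n\geq1$, we can arrange that $\int\{U,V\}W\neq0$.

Also $\int\phi^2\phi^{(q)}\neq0$ for some $\phi$ with small support. Otherwise its first variation $2\phi\phi^{(q)}+(-1)^q(\phi^2)^{(q)}$ would always vanish, which fails where $\phi=e^t$. When we replace $\phi(t)$ by $\phi(\lambda t)$, the two terms scale like $\lambda^{q-1}$ and $\lambda^q$. So their sum is nonzero for some $\lambda\geq1$.
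\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
All the kernels below depend linearly on $\cc$, have supports in fixed balls, and lose a bounded number of derivatives. We write $\approx$ for equality modulo symmetric kernels and $\partial_3$ of such $3$-kernels. Set $\pi\cc=\cc-\Sigma(\partial_2\cc)$. We want $\pi\cc\approx0$. By Lemma \ref{notcocycle} we may assume that $\omega(\cc)=0$.

\smallskip\noindent\emph{Kernels away from the diagonal.}
Let $\cc'$ vanish on a fixed neighborhood of the diagonal. We claim that $\pi\cc'=\cc'\approx0$. By a partition of unity, we may assume that $\cc'$ is supported in $O\times O'$, where $O$ and $O'$ have disjoint closures. Let $\chi'=1$ near $\ol O$ and $\chi'=0$ near $\ol{O'}$. By \eqref{brackets} in the first variable, $\cc'=\partial_3\sum_i\chi'p_i\otimes(a_i\otimes1)\cc'$, since the other brackets vanish.

\smallskip\noindent\emph{Lie derivatives.}
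Let $\mathfrak h$ be the span of $p_1,\dots,p_{2n+1}$. Let $\mathfrak s\cong\mathfrak{sp}(2n)$ be the space of quadratic forms in $(x,y)$, and set $\mathfrak p=\mathfrak h\oplus\mathfrak s\oplus\R p_0$. For $p\in\mathfrak p$, define $L_p(u\otimes v)=[p,u]\otimes v+u\otimes[p,v]$. We claim that
\begin{equation}\label{lie}
\pi L_p\cc'\approx0
\end{equation}
for kernels $\cc'$ supported well inside $\{\chi=1\}^2$.

Computing $\partial_3(\chi p\otimes\cc')$ gives $L_p\cc'\approx\chi p\otimes\partial_2\cc'$. Also $\partial_2L_p\cc'=[p,\partial_2\cc']$. So we need $\chi p\otimes u\approx\Sigma([p,u])$. The function $[\chi p,\chi p_i]-\chi[p,p_i]$ vanishes near the support of $u$. Hence, computing $\partial_3(\chi p\otimes\chi p_i\otimes a_iu)$ and using the first claim,
\[
\chi p\otimes[p_i,a_iu]\approx\chi p_i\otimes[p,a_iu]+\chi[p,p_i]\otimes a_iu .
\]
We sum over $i$, and use \eqref{brackets} and $[p,a_iu]=a_i[p,u]+(X_pa_i)u$. This gives
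\[
\chi p\otimes u\approx\Sigma([p,u])+\sum_i\chi p_i\otimes(X_pa_i)u+\sum_i\chi[p,p_i]\otimes a_iu .
\]
Now $a_0$ is constant and all the $[p,p_i]$ lie in $\mathfrak h$. So the last two sums add up to $\sum_{i\geq1}\chi p_i\otimes f_iu$, where $\sum f_iX_{p_i}=[X_p,\sum a_iX_{p_i}]=0$. Thus all the $f_i$ vanish, and \eqref{lie} follows.

\smallskip\noindent\emph{Decomposition of $\cc$.}
It is now enough to write $\cc$ as a sum of terms $L_p\cc_p$ and of a kernel that vanishes near the diagonal. Write the two variables as $(mw,m)$, and set $\bar\cc(w)=\int\cc(mw,m)\,dm$. The flows of $\mathfrak s$ and $p_0$ are group automorphisms, so
\[
\ol{L_p\cc}=X_p\bar\cc\quad(p\in\mathfrak s),\qquad\ol{L_{p_0}\cc}=(E-2q)\bar\cc .
\]
In the second formula, $2q=(2n+2)+4$ comes from the divergence of $E$ and the two terms $-2u$.

Give $t$ the weight $2$, and write $\bar\cc$ as its Taylor polynomial of weighted degree at most $2q$ plus a remainder $R$. Then $R=(E-2q)f$, with $f(w)=\int_0^1s^{-2q-1}R(\delta_sw)\,ds$. On bounded sets, the $C^r$ norm of $f$ is at most $C_r\|\cc\|_{r+2q+1}$.

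On polynomials of weighted degree less than $2q$, the operator $E-2q$ is invertible. In degree $2q$ we have the terms $t^jP(x,y)$, where $P$ is homogeneous of degree $2(q-j)$. For $j<q$ these form a nontrivial irreducible $\mathfrak s$-module, so they are sums of terms $X_pf_p$ with $p\in\mathfrak s$. The coefficient of $t^q$ is $\omega(\cc)/q!=0$. Altogether $\bar\cc=(E-2q)f_{p_0}+\sum_pX_pf_p$, where $p$ runs over a basis of $\mathfrak s$.

Take cut-offs $\theta_1,\theta_2,\theta_3$ with $\int\theta_1=1$, $\theta_3=1$ near $0$, and $\theta_2=1$ near the support of $\theta_3$. Set $\cc_p(mw,m)=\theta_1(m)\theta_2(w)f_p(w)$ and $\cc'=\cc-\sum L_p\cc_p$, including $p=p_0$. The kernel $(1-\theta_3(w))\cc'$ vanishes near the diagonal.

The kernel $\theta_3(w)\cc'$ has integral zero in $m$ for each $w$. By successive integrations it is a sum of partial derivatives in $m$ of compactly supported kernels. Each coordinate field is $\sum_{i\geq1}e_iX_{p_i}$ with polynomial $e_i$. Since all these fields are divergence free, it acts as $h\mapsto\sum X_{p_i}(e_ih)$. Finally, for $p\in\mathfrak h$, $L_p$ is just $X_p$ acting on $m$ with $w$ fixed. So $\theta_3\cc'$ is a sum of terms $L_{p_i}\cc_i$, as needed.
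\end{proof}

\section{We cancel the main symbols and prove Theorem \ref{step}}\label{S6}

Let $W=\prod_{j\le L}g_j\wedge h_j$ be as in the theorem. We choose $\Lambda$ in Subsection \ref{S62}. By \eqref{hyp} and interpolation, the entries of $W$ have order $1$.

\subsection{Computing modulo thin symbols}

A symbol has \emph{type $(a,b)$} if its entries have orders $a$ and $b$. We always require $a,b\geq2/3$. The symbol is \emph{main} if we can take $a+b=2$, and \emph{thin} if we can take $a+b=8/3$.

We keep our word in the form $PT$, where $P$ is made of main symbols and $T$ of thin ones. At first $P=W$ and $T=\emptyset$. A \emph{rule} replaces a short subword of $P$ by another one, through a bounded number of moves that create a bounded number of thin symbols. We push these to the right, into $T$, by the first identity of \eqref{I3}. This conjugates their entries by the value of a part of $P$, so they stay thin, and it creates no other symbol.

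We write $V\equiv V'$ when rules lead from $V$ to $V'$. Rules are reversible, by \eqref{I1}. A thin symbol can be dropped from $P$. Main symbols commute, by \eqref{I3}, since $k'\wedge k$ has type $(2,2)$.

Suppose $g\wedge h$ and $g'\wedge h$ are main, of the same type $(a,b)$. Then $g\wedge[g',h]$ is thin, so \eqref{I2} gives $gg'\wedge h\equiv(g\wedge h)(g'\wedge h)$. In particular $\nu g\wedge h\equiv g\wedge h$ if $\nu\wedge h$ is thin. The same holds in the second entry.

For functions, write $u\wedge v$ for $\exp u\wedge\exp v$. If $u$ and $u'$ have order $a$, then $\exp(u+u')=\nu\exp u\exp u'$, where $\nu$ has order $2a$. Since $2a+b\geq8/3$, we obtain for main symbols of the same type
\begin{equation}\label{add}
(u+u')\wedge v\equiv(u\wedge v)(u'\wedge v),\qquad u\wedge(v+v')\equiv(u\wedge v)(u\wedge v').
\end{equation}

Next let $u,v,w$ have order $2/3$, and apply \eqref{I4} to their flows. By \eqref{comm}, $[\exp u,\exp v]$ differs from $\exp(-[u,v])$ by a factor of order $2$. Also ${}^{\exp v}\exp w$ differs from $\exp w$ by a factor of order $4/3$. Both corrections are thin, so with \eqref{add},
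\begin{equation}\label{jac}
([u,v]\wedge w)\,([v,w]\wedge u)\,([w,u]\wedge v)\equiv\emptyset .
\end{equation}

Real scalars can be moved across the wedge. Let $\eps'$ be the power of $2$ with $\eps\le\eps'<2\eps$. Let $\psi,\psi'$ have order $0$, and let $s,s'\in\R$ have orders $a,b\geq2/3$ with $a+b=2$. Then
\begin{equation}\label{scalar}
s\psi\wedge s'\psi'\equiv\eps'\psi\wedge(ss'/\eps')\psi',
\end{equation}
using at most $C\log^C(1/\eps)$ rules. Indeed, if $|s|$ or $|s'|$ is at most $\eps^2$, both sides are thin. So \eqref{add} and binary expansions reduce us to $O(\log^2(1/\eps))$ cases where $|s|$ and $|s'|$ are powers of $2$ larger than $\eps^2/2$. In these cases we use $(-u)\wedge v\equiv u\wedge(-v)$ and $2u\wedge v\equiv(u\wedge v)^2\equiv u\wedge2v$, the latter $O(\log(1/\eps))$ times. All intermediate symbols are main.

\subsection{Fourier expansions}\label{S62}

Fix balls $B_1\Subset B_2\Subset B_3$, with $B_1$ from Proposition \ref{linear}. Let $\chi_i$, $i=1,2$, be equal to $1$ on $B_i$ and supported in $B_{i+1}$. Let $(\phi_\mu)$ be the real orthonormal trigonometric basis of a cube containing $B_3$, and call $|\mu|$ the frequency. Set $\psi_\mu=\chi_2\phi_\mu$. A function supported in $B_2$ is $\sum u_\mu\psi_\mu$, where the $u_\mu$ are its Fourier coefficients.

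For a $2$-kernel $\cc$ of order $2$ supported in $B_2^2$, define the word
\[
S(\cc)=\prod_{|\mu|,|\nu|\le\Lambda}\eps'\psi_\mu\wedge(\cc_{\mu\nu}/\eps')\psi_\nu .
\]
Each of the following equivalences uses at most $\Lambda^C$ rules.
\begin{itemize}
\item[(F1)] $S(\cc)S(\cc')\equiv S(\cc+\cc')$, by \eqref{add}.
\item[(F2)] $S(\cc)\equiv\emptyset$ if $\cc$ has order $3$, since its symbols are then thin. The same holds if $\cc$ is symmetric: write $S(\cc)\equiv S(\cc/2)^2$, and cancel the term $(\mu,\nu)$ of one copy with the term $(\nu,\mu)$ of the other, by \eqref{scalar} and \eqref{I1}.
\item[(F3)] $u\wedge v\equiv S(u\otimes v)$ if $u,v$ are supported in $B_2$, have orders $a,b\ge 2/3$ with $a+b=2$, and have Fourier tails beyond $\Lambda$ of order $3$. Indeed the tails give thin symbols, and then \eqref{add} and \eqref{scalar} apply.
\end{itemize}

Set $u_j=\ell(g_j)$, $v_j=\ell(h_j)$ and $\cc=\sum_ju_j\otimes v_j$. By \eqref{log}, $g_j\wedge h_j\equiv u_j\wedge v_j$. Since $\ol W=1$, \eqref{comm} shows that $\partial_2\cc=\sum[u_j,v_j]$ has order $3$.

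Let $\bb$ come from Proposition \ref{linear}. It has order $2$. Expand it in the products of three functions $\chi_1\phi_\mu$, and let $\bb'$ be the part where all frequencies are at most $\Lambda^{19/20}$. Sharing each coefficient equally between the factors, we see that $\bb'$ is a sum of at most $\Lambda^C$ terms $u\otimes v\otimes w$, with $u,v,w$ of order $2/3$.

We need three kinds of tails to be small.
\begin{itemize}
\item By \eqref{hyp}, the $C^r$ norms of $u_j$, $v_j$ and $\bb$ are at most $K_r'\eps^{-D'}\Lambda^{9r/10}$. We cut the first two at $\Lambda$ and the last at $\Lambda^{19/20}$.
\item The $C^r$ norms of the factors $u,v,w$ and of their brackets are at most $C_r\Lambda^{19(r+1)/20}$. We cut them at $\Lambda$.
\end{itemize}
So for $\eps$ small and all $r\ge 6n+4$, each tail has a sup norm at most $K''_r\eps^{-D''}\Lambda^{-r/20}$. Here $K_r''$ and $D''$ depend only on $n$, $(K_r)$ and $D$, and not on the choice of the function $\Lambda\le\eps^{-o(1)}$.

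We now choose $\Lambda$. Let $\gamma_i=(8/9)^i$, and pick $r_i\ge 6n+4$ with $\gamma_ir_i/20\geq D''+11$. Choose $\eps^{(i)}\le1/K''_{r_i}$ so small that $\eps^{(i)}\le(\eps^{(i-1)})^2$ and $\log(1/\eps)\le\eps^{-\gamma_i}$ for $\eps\le\eps^{(i)}$. Set $\Lambda(\eps)=\eps^{-\gamma_i}$ for $\eps^{(i+1)}<\eps\le\eps^{(i)}$. Then \eqref{Lam} holds, because $\frac54\cdot\frac89=\frac{10}9$. All the tails are at most $\eps^{10}$, so by interpolation they have order $10$.

By (F3) and (F1), $W\equiv S(\cc)$, with at most $L\Lambda^C$ rules. By Proposition \ref{linear}, $\cc$ is the sum of $\partial_3\bb'$, a symmetric kernel, and a kernel of order $3$. So $S(\cc)\equiv S(\partial_3\bb')$. For each term of $\bb'$, (F3) and \eqref{jac} give $S(\partial_3(u\otimes v\otimes w))\equiv\emptyset$. Hence $W\equiv\emptyset$.

In other words, $\eps^{-o(1)}$ moves turn $W$ into a word $T$ made of at most $L\Lambda^C$ thin symbols, where $C$ depends only on $n$.

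\subsection{We balance the thin symbols}

A thin symbol may still have an entry as large as $\eps^{2/3}$. We repair this with exact identities.

\begin{lem}\label{balance}
With $O(\log(1/\eps))$ moves, a thin symbol can be turned into a product of $O(\log(1/\eps))$ symbols of type $(4/3,4/3)$.
\end{lem}

\begin{proof}
By symmetry we may consider $g\wedge h$ of type $(a,b)$, with $a\le4/3\le b$ and $a+b=8/3$. Set $u=\ell(g)$ and $g_i=\exp(2^{-i}u)$. Then $g=g_0\nu$, where $\nu$ has order $2a\geq4/3$. By \eqref{I2},
\[
g\wedge h\sim({}^{g_0}\nu\wedge{}^{g_0}h)(g_0\wedge h),
\]
and the first symbol has the right type.

Set $h_0=h$, $h_i'={}^{g_{i+1}}h_i$ and $h_{i+1}=h_i'h_i$. Since $g_i=g_{i+1}^2$, \eqref{I2} and \eqref{I5} give
\[
g_i\wedge h_i\sim(g_{i+1}\wedge h_i')(g_{i+1}\wedge h_i)\sim(g_{i+1}\wedge h_{i+1})\big(h_i'\wedge[h_i,g_{i+1}]\big).
\]
We stop at the first $i$ with $2^i\geq\eps^{a-4/3}$, when $g_i$ has order $4/3$. Each $h_i$ is a product of $2^i$ conjugates of $h$ by maps $\exp(su)$, $0\le s\le1$. By \eqref{tame}, it has order $b-(4/3-a)=4/3$ up to the stopping time. So all the symbols obtained have the right type.
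\end{proof}

Let $W'$ be obtained from $T$ by Lemma \ref{balance}. It is a relation, because moves preserve values. Its length is at most $L\Lambda^{C_*}$, and $|W'|_0\le\eps^{5/4}$ because its entries have order $4/3$. All the variables of our moves have order $2/3$, so Lemma \ref{move} gives the chain $Y$. All supports lie in a fixed ball $B(\rho)$.

Only the second half of \eqref{concl} is left. The functions whose flows appear in $P$ are the $u_j$, the $v_j$, sums of terms $s\psi_\mu$ with $|\mu|\le\Lambda$ and $\sum|s|\le1$, and the factors of $\bb'$ and their brackets, up to signs. Apart from $u_j$ and $v_j$, they all satisfy $\|u\|_{r+1}\le C_r\eps^{-1}\Lambda^r$.

Each entry of $W'$ is built from their flows and the entries of $W$ by a bounded number of nested operations of two kinds:
\begin{itemize}
\item $g\mapsto\exp(s\,\ell(g))$, with $|s|\le1$;
\item taking a product of at most $1/\eps$ maps or inverses, with a small sum of $|\cdot|_1$ norms.
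\end{itemize}
The depth is bounded for three reasons. Between two of the steps above, $P$ consists only of flows of these functions and symbols of $W$. Each thin symbol is created by one such step and then conjugated by the value of one subword of $P$. And Lemma \ref{balance} describes $h_i$ as a single product. By \eqref{tame} and \eqref{log}, each operation multiplies the $C^r$ bounds by at most $C_r\eps^{-2}$, where $C_r$ depends only on $n$ and $r$. This gives \eqref{concl}, and Theorem \ref{step} follows. \qed

\section{We iterate at smaller sizes}\label{S7}

The next proposition is the local form of our result. Its proof ends in Section \ref{S8}.

\begin{pro}\label{local}
Let $\mathcal B$ be a bounded set of maps supported in $B$, and let $L_0\geq1$. If $\eps$ is small enough, then $\st\ch(W)$ is a boundary in $\X$ for every relation $W$ of length at most $L_0$, with entries in $\mathcal B$, such that $|W|_0\le\eps$.
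\end{pro}

Set $\eps_k=\eps^{(5/4)^k}$ and $W_0=W$. We apply Theorem \ref{step} to $W_k$ with the parameter $\eps_k$, and get $W_{k+1}$ by conjugating $W_k'$ with $\delta_{1/\rho}$. Then $W_{k+1}$ is supported in $B$, $|W_{k+1}|_0\le\eps_{k+1}$, and
\[
|W_{k+1}|_r\le C_r'\eps_k^{-A}\big(|W_k|_r+\Lambda_k^r\big),\qquad\Lambda_k=\Lambda(\eps_k),
\]
where $C_r'\geq1$ depends only on $n$ and $r$.

We must check the assumptions at each step. Let $H_r=1+\sup_{\mathcal B}|g|_r$, and let $L_k$ be the length of $W_k$. Since $\eps_k^{5}=\eps_{k+1}^4$ and $\Lambda_k\le\Lambda_{k+1}^{9/10}$, induction gives
\[
|W_k|_r\le H_r(2C_r')^k\eps_k^{-4A}\Lambda_k^{9r/10},\qquad L_k\le\Lambda_k^{9C_*},
\]
provided that $L_0\le\Lambda_0^{9C_*}$. For $\eps\le1/2$ we have $H_r(2C_r')^k\le K_r\eps_k^{-1}$, with
\[
K_r=H_r\sup_k\,(2C_r')^k\,2^{-(5/4)^k}<\infty .
\]
So we use Theorem \ref{step} with this sequence and $D=\max(4A+1,9C_*)$. These are fixed before $\Lambda$, and $\eps$ is chosen last. The iteration then never stops.

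We return to the original scale by conjugating step $k$ with $\delta_\rho^k$. This costs a factor $\rho^{Ck}=\eps_k^{-o(1)}$. We get bar cycles $Z_k$ and chains $Y_k$ such that
\begin{equation}\label{tel}
Z_0=\ch(W),\qquad Z_k-Z_{k+1}=\partial Y_k .
\end{equation}
Their numbers of simplices and the radii of their supports are $\eps_k^{-o(1)}$, and their entries satisfy $|g|_r\le C_r\eps_k^{1/3}$. They all lie in the domain of $\st$, by (S2). So the cycles $\st Z_k$ all have the same class in $H_2(\X)$, and we need to show that it vanishes.

\section{We stack the pieces in slots}\label{S8}

\subsection{Families of simplices}

An \emph{index set} is a disjoint union $J=\bigsqcup_kJ_k$ of finite sets with $\sharp J_k\le\eps_k^{-o(1)}$. For $j\in J_k$ we write $\eps(j)=\eps_k$. A family of positive numbers is \emph{tempered} if it is $\eps(j)^{-o(1)}$. Numbering $J$ level by level, we identify $j$ with a positive integer, which is then tempered.

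Let $R=(R_j)$ be tempered, with $R_j\geq1$. We normalize each simplex of $\X$ so that its last vertex is the identity. Let $\X_R(J)$ be the simplicial set of families $(\sigma_j)_{j\in J}$ of simplices, with $\sigma_j$ supported in $B(R_j)$, such that for some $\gamma>0$ and all $r$,
\[
\sup_{\Delta^p}|\sigma_j|_r\le C_r\,\eps(j)^\gamma .
\]
By \eqref{scale}, conjugation by dilations of tempered ratio or inverse ratio preserves bounds of this type.

\begin{lem}\label{H1}
The map $H_1(\X_R(J))\to H_1(\X_{C_0R}(J))$ is zero.
\end{lem}

\begin{proof}
Take a family of paths, and cut all of them into the same large number of pieces. After dilation into $B$, the pieces form a bounded set and are as close to the identity as we like. For large $j$ this comes from the decay, and for the other $j$ from continuity. We straighten them by (S1), apply Proposition \ref{small} for each $j$, and dilate back. The chains $\st\varphi$ have the same shape for all $j$, so they form a chain of $\X_{C_0R}(J)$ that bounds the straightened family.
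\end{proof}

A \emph{slot system} assigns to each $j$ a tempered number (possibly zero) of similarities $\lambda$, with tempered inverse ratios. We require that all the balls $\lambda B(C_0R_j)$, called the slots, be disjoint and contained in $B$. It defines a simplicial map
\[
\Phi:\X_{C_0R}(J)\to\X,\qquad\Phi\big((\sigma_j)\big)=\prod_j\prod_\lambda\lambda\sigma_j\lambda^{-1}.
\]
The product converges in every $C^r$, uniformly on $\Delta^p$, by \eqref{scale}.

\begin{lem}\label{additive}
If a slot system $\Phi$ is split into two systems $\Phi'$ and $\Phi''$, then $\Phi_*=\Phi_*'+\Phi''_*$ on $H_2(\X_R(J))$.
\end{lem}

\begin{proof}
The map $\Phi$ is the diagonal of $\X_R(J)$, followed by the inclusion in $\X_{C_0R}(J)^2$, followed by the simplicial map $(\sigma,\sigma')\mapsto\Phi'(\sigma)\Phi''(\sigma')$. By the K\"unneth formula, the diagonal sends a class $\xi$ to the sum of $\xi\times\mathrm{pt}$, $\mathrm{pt}\times\xi$, and products of classes of degree $1$. These products die under the inclusion, by Lemma \ref{H1}.
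\end{proof}

\subsection{The positions of the slots do not matter}

Fix three similarities $T_0=\delta_{1/4}$, $T_1$ and $T_*$, of ratio $1/4$, that map $B$ onto disjoint balls of $B$. For a binary string $\omega=\omega_1\dots\omega_l$, set $T_\omega=T_{\omega_1}\cdots T_{\omega_l}$. The balls $T_\omega T_*B$, over all strings, are disjoint.

Choose strings $\omega(j)$ of length at most $C\log(j+1)$, none of which is a prefix of another. The balls $T_{\omega(j)}B$ are disjoint too.

A \emph{layout} is a slot system with one similarity $\kappa_j$ for each $j$, of ratio $4^{-l_j}$ with $l_j$ an integer, and with all its slots in $T_*B$. Layouts exist: take $T_*T_{\omega(j)}$ composed with a suitable power of $T_0$.

\begin{lem}\label{layout}
All layouts induce the same map $H_2(\X_R(J))\to H_2(\X)$.
\end{lem}

\begin{proof}
Let $(\kappa_j)$ be a layout, and let $\tau(j)$ be strings with $4^{|\tau(j)|}$ tempered. We first show that the systems $(\kappa_j)$ and $(T_{\tau(j)}\kappa_j)$ induce the same map.

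For $0\le i\le|\tau(j)|$, let $\lambda_{j,i}=T_{\tau'}\kappa_j$, where $\tau'$ consists of the last $i$ letters of $\tau(j)$. These similarities form a slot system. By Lemma \ref{additive}, the map induced by a subsystem is a finitely additive function of the set of pairs $(j,i)$ that it uses.

For $a=0,1$, let $S_a$ be the set of pairs such that $\lambda_{j,i+1}=T_a\lambda_{j,i}$. Conjugation by $T_a$ sends the subsystem $S_a$ to the subsystem $\{(j,i+1):(j,i)\in S_a\}$. By (S3), they induce the same map. Adding over $a$, we find that $\{i<|\tau(j)|\}$ and $\{i>0\}$ induce the same map. Subtracting the common part, so do $\{i=0\}$ and $\{i=|\tau(j)|\}$, as announced.

Now let $(\kappa_j)$ and $(\kappa_j')$ be two layouts, with ratios $4^{-l_j}$ and $4^{-l_j'}$. Set
\[
m_j=m_*+\Big\lceil\big(\log(j+1)\,\log(1/\eps(j))\big)^{1/2}\Big\rceil,
\]
where $m_*$ is a large constant. Since $j$ is tempered, $4^{m_j}$ is tempered and $m_j/\log(j+1)\to\infty$. By the first part, we may replace our layouts with
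\[
T_{\omega(j)}T_0^{\,m_j+l_j'}\kappa_j\qquad\text{and}\qquad T_{\omega(j)}T_0^{\,m_j+l_j}\kappa_j' .
\]
The similarities $T_0^{m_j+l_j'}\kappa_j$ and $T_0^{m_j+l_j}\kappa_j'$ have the same ratio, and their slots lie in $B(4^{-m_j})$. So they differ by a left translation, generated by some $p^{(j)}\in\mathfrak h$ of size at most $C4^{-m_j}$. Let $\theta$ be a cut-off equal to $1$ on $B(1/2)$ and supported in $B$, and set
\[
h_s=\prod_jT_{\omega(j)}\exp\big(s\,\theta p^{(j)}\big)T_{\omega(j)}^{-1},\qquad0\le s\le1 .
\]
By \eqref{scale}, the $j$-th factor has $|\cdot|_r\le C_r(j+1)^{Cr}4^{-m_j}$, which is summable. So $h_s$ is a path in $G$ from the identity. The map $h_1$ conjugates one system to the other, and (S3) concludes.
\end{proof}

For a $2$-cycle $\xi$ of some $\X_R(J)$, we let $\tr_J\xi\in H_2(\X)$ be its image by any layout. This does not depend on $R$, since a layout for larger radii also serves for smaller ones. It is linear in $\xi$ and vanishes on boundaries. By Lemma \ref{additive} it is additive when we split $J$ in two. By Lemma \ref{layout} it is unchanged when we relabel $J$, even if the levels are shifted by one.

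\subsection{End of proof of Proposition \ref{local}}

We may drop finitely many terms in \eqref{tel}, and start at a large level $k_0$. Let $g$ be an edge of one of the remaining simplices, and let $R(g)\geq1$ be the least radius of a centered ball that supports it. After dilation by $1/R(g)$, these edges form a bounded set, and they are uniformly small if $k_0$ is large.

For each $g\neq1$ we choose, once and for all, a word $W(g)$: we apply Proposition \ref{small} to the dilated map, with its own $|\cdot|_0$ as the parameter, and dilate back. For $g=1$ we take all entries equal to $1$. If $g$ occurs at level $k$, then $W(g)$ has a radius $\eps_k^{-o(1)}$, and $|W(g)|_r\le C_r\eps_k^{1/30}$. This defines $\zeta$ by \eqref{zeta}.

Consider sequences $(c_k)$ of $2$-chains made of simplices of the $Z_k$ and faces of the $Y_k$, of level $k$ or $k+1$, with $\eps_k^{-o(1)}$ terms. Write $c_k=\sum_{j\in J_k^+}\sigma_j-\sum_{j\in J_k^-}\sigma_j$. The cycles $\zeta(\sigma_j)$ all have the same shape, so $(\st\zeta(\sigma_j))_{j\in J^\pm}$ is a cycle of some $\X_R(J^\pm)$. Set
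\[
\tau\big((c_k)\big)=\tr_{J^+}\big(\st\zeta(\sigma_j)\big)-\tr_{J^-}\big(\st\zeta(\sigma_j)\big).
\]
Adding the same simplices to $J^+$ and $J^-$ does not change this. So $\tau$ is well defined and additive.

Let $(y_j)_{j\in J}$ be the family of $3$-simplices that appear in the $Y_k$ with a given sign. In $\sum_i(-1)^i\zeta(\partial_iy_j)$ the terms $\varphi$ cancel, in the same way for all $j$. So the corresponding cycle of $\X_R(J)$ is the boundary of the simplex $(\st y_j)_j$. Hence $\tau((\partial Y_k))=0$, and \eqref{tel} gives
\[
\tau(Z_{k_0},Z_{k_0+1},\dots)=\tau(Z_{k_0+1},Z_{k_0+2},\dots).
\]
By additivity and relabeling, the left side is the right side plus $\tau(Z_{k_0},0,0,\dots)$. So this last term vanishes. It involves finitely many slots, so by additivity and (S3) it is the class of $\st\zeta(Z_{k_0})=\st Z_{k_0}$. This proves Proposition \ref{local}. \qed

\section{From one ball to any contact manifold}\label{S9}

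Let $M$ be as in Theorem \ref{main}. We use the standard Legendrian chart, due to Lychagin (see \cite{Ry}). For each compact set $K$, it is a homeomorphism $g\mapsto F_g$ between a neighborhood of the identity in the contactomorphisms supported in $K$ and a neighborhood of $0$ in the smooth functions supported in $K$. Moreover $g$ and $F_g$ have the same support. If $F_g=F_h$ on an open set, then $g=h$ on any given compact subset of it, provided that $g$ and $h$ are close enough to the identity.

This chart defines $\st$ as in Subsection \ref{S21}, with (S1) and (S3). By (S1), the class of a small straightened cycle does not depend on the chart.

For an open set $O\subset M$, consider the sequences $(g_l)$ in $G$ that are supported in a common compact subset of $O$ and tend to the identity in $C^\infty$. Let $\mu(O)$ be the group of these sequences, modulo those that are eventually trivial. It is a normal subgroup of $\mu(M)$, and
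\begin{equation}\label{frag}
\mu(O)\cap\mu(O')=\mu(O\cap O'),\qquad\mu(O)\,\mu(O')=\mu(O\cup O').
\end{equation}
For the second identity, take the first factor to be generated by $\chi F_{g_l}$. Here $\chi$ is compactly supported in $O$, and equal to $1$ near the part of the common support that lies outside $O'$.

Each $\mu(O)$ is perfect. Indeed \eqref{frag} reduces this to sequences supported in a Darboux ball $B$ such that $\ol{B(C_0)}\subset O$, and then Proposition \ref{small} applies.

Let $\mathcal A$ be the group of sequences in $H_2(\X(M))$, modulo those that are eventually zero. Straightening term by term defines a homomorphism
\[
\Theta:H_2(\mu(M))\to\mathcal A .
\]

\begin{lem}\label{theta}
We have $\Theta=0$.
\end{lem}

\begin{proof}
Say that $O$ is \emph{good} if $\Theta$ vanishes on the image of $H_2(\mu(O))$.

A Darboux ball $B$ is good. Indeed a class of $H_2(\mu(B))$ comes from a sequence of relations $W_l$ of a fixed length. By Proposition \ref{local}, $\st\ch(W_l)$ bounds in $\X(\HH)$ for $l$ large. A strong dilation brings the filling inside $B$. On the support of the cycle, this dilation agrees with the end of a compactly supported contact isotopy of $B$. By (S3), the cycle bounds in $\X(M)$.

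Since $\mu(M)$ is perfect, $\Theta$ defines a central extension $\mathcal E$ of $\mu(M)$ by $\mathcal A$. Since $\mu(O)$ is perfect, $O$ is good exactly when $\mathcal E$ splits over $\mu(O)$, and the splitting $s_O$ is then unique. By uniqueness, the image of $s_O$ is normal in $\mathcal E$.

Let $O$ and $O'$ be good. The product of the images of $s_O$ and $s_{O'}$ is a subgroup, which projects onto $\mu(O\cup O')$. Suppose that $s_O(f)s_{O'}(f')\in\mathcal A$. Then $f'=f^{-1}$ lies in $\mu(O\cap O')$. The two splittings agree on this perfect group, so the product is trivial. Hence $O\cup O'$ is good. Every cycle of $\mu(M)$ is supported in a finite union of Darboux balls, so $\Theta=0$.
\end{proof}

We can now prove Theorem \ref{main}. Take a cycle of $\X(M)$, of degree $1$ or $2$. By $l$ barycentric subdivisions and (S1), it is homologous, for $l$ large, to $\st Z_l$. Here $Z_l$ is a bar cycle whose entries have supports in a fixed compact set and tend uniformly to the identity as $l\to\infty$.

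List all the pairs $(l,g)$, where $g$ is an edge of $Z_l$. This gives one element of $\mu(M)$, which is perfect. So for $l$ large these edges have words $W_l(g)$ of a fixed length, supported in a fixed compact set, whose entries tend uniformly to the identity. In degree $1$ we are done, because $Z_l=\partial\varphi(Z_l)$.

In degree $2$, list all the pairs $(l,\sigma)$, where $\sigma$ is a simplex of $Z_l$. The cycles $\zeta(\sigma)$, defined with the words $W_l$, form one $2$-cycle of $\mu(M)$. By Lemma \ref{theta}, all but finitely many of the $\st\zeta(\sigma)$ are boundaries. So $\st Z_l=\st\zeta(Z_l)$ is a boundary for $l$ large. This completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{HRT}

\bibitem[DP]{DP} G. David and P. Perstneva, \emph{On a control problem for two orthogonal nets of curves in the plane}, arXiv:2610.11569.

\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, \emph{The space of tight contact structures on $\R^3$ is contractible}, arXiv:2108.09452.

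\bibitem[Fu]{Fu} D. B. Fuks, \emph{Cohomology of infinite-dimensional Lie algebras}, Consultants Bureau, 1986.

\bibitem[HRT]{HRT} S. Haller, T. Rybicki and J. Teichmann, \emph{Smooth perfectness for the group of diffeomorphisms}, arXiv:math/0409605.

\bibitem[Ha]{Ha} R. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem[Ma1]{Ma1} J. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology 10 (1971).

\bibitem[Ma2]{Ma2} J. Mather, \emph{Commutators of diffeomorphisms}, Comment. Math. Helv. 49 (1974).

\bibitem[Mi]{Mi} C. Miller, \emph{The second homology group of a group; relations among commutators}, Proc. Amer. Math. Soc. 3 (1952).

\bibitem[Na]{Na} S. Nariman, \emph{On flat manifold bundles and the connectivity of Haefliger's classifying spaces}, arXiv:2202.00052.

\bibitem[NY]{NY} S. Nariman and M. Yazdi, \emph{Problem list on foliations and diffeomorphism groups}, arXiv:2503.18274.

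\bibitem[Ry]{Ry} T. Rybicki, \emph{Commutators of contactomorphisms}, Adv. Math. 225 (2010).

\bibitem[Th]{Th} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem[Ts1]{Ts1} T. Tsuboi, \emph{On $2$-cycles of $B\mathrm{Diff}(S^1)$ which are represented by foliated $S^1$-bundles over $T^2$}, Ann. Inst. Fourier 31 (1981).

\bibitem[Ts2]{Ts2} T. Tsuboi, \emph{The Godbillon--Vey invariant and the foliated cobordism group}, Proc. Japan Acad. Ser. A 68 (1992).

\bibitem[Ts3]{Ts3} T. Tsuboi, \emph{On the simplicity of the group of contactomorphisms}, Adv. Stud. Pure Math. 52 (2008).

\end{thebibliography}
\end{document}
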